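\documentclass[reqno,10pt,a4paper]{amsart}
\usepackage[a4paper,left=24mm,right=24mm,top=27mm,bottom=30mm]{geometry}
\usepackage{amsmath,amssymb,mathrsfs}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\allowdisplaybreaks[2]

\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\D}{\mathsf D}
\newcommand{\B}{\mathsf B}
\newcommand{\I}{\mathcal I}
\newcommand{\one}{\mathbf 1}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\jb}[1]{\langle #1\rangle}

\begin{document}

\title[Logarithmic relaxation under subquadratic confinement]{Sharp logarithmic relaxation and escape of angular momentum for the Boltzmann equation with subquadratic confinement}
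\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the nonlinear cutoff Boltzmann equation, including hard spheres, in the potential $\Phi(x)=\jb x^p/p$ with $1<p<2$. Angular momentum is conserved, but no equilibrium carries any. We prove that every solution in the DiPerna--Lions class nevertheless approaches the non-rotating equilibria in $L^1$, and that the total time it spends at distance greater than $\delta$ from them is at most $\exp(C\delta^{-2p/(2-p)})$. No smallness, regularity or lower bound is assumed. The exponent is sharp. Every small perturbation of an equilibrium with angular momentum $J\ne0$ relaxes algebraically to a truncated rotating Maxwellian and stays near it for a time $\exp(c|J|^{-2p/(2-p)})$. Thus the optimal uniform rate of relaxation, in time average, is $(\log t)^{-(2-p)/(2p)}$. As a consequence, the angular momentum escapes to spatial infinity, and the equilibria are nonlinearly unstable in the weighted $L^2$ spaces in which He, Ji and Li proved their linear stability.
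\end{abstract}

\keywords{Boltzmann equation, confining potential, renormalized solution, angular momentum, metastability, logarithmic decay}
\subjclass[2020]{35Q20, 35B35, 35B40, 82C40}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}
A confined gas is expected to converge to the equilibrium that has its conserved quantities. He, Ji and Li \cite{HJL} showed that for
\begin{equation}\label{Phi}
\Phi(x)=\frac1p\jb x^p,\qquad 1<p<2,
\end{equation}
such an equilibrium usually does not exist. The dynamics conserves angular momentum, while all rotating Maxwellians have infinite mass. They deduced that a rotating gas cannot converge in a topology that controls angular momentum, and left its nonlinear behavior open.

In this paper we show that the gas stops rotating, and we find how long this takes. The time scale is governed by the exponent
\[
\kappa:=\frac1p-\frac12=\frac{2-p}{2p}\in\Big(0,\frac12\Big).
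\]

\subsection{The Boltzmann equation}
For $t\ge0$ and $z=(x,v)\in\R^6$ we consider
\begin{equation}\label{BE}
\D F=Q(F,F),\qquad \D:=\partial_t+v\cdot\nabla_x-\nabla\Phi\cdot\nabla_v,\qquad F(0)=F_0.
\end{equation}
Here $Q(F,G)=Q^+(F,G)-G\,\nu[F]$, where
\[
Q^+(F,G)=\int_{\R^3\times\mathbb S^2}\B\,F'_*G'\,d\sigma dv_*,\qquad
\nu[F]=\int_{\R^3\times\mathbb S^2}\B\,F_*\,d\sigma dv_*.
\]
Primes and stars denote evaluation at $v_*$ and at $v',v'_*=\frac12(v+v_*)\pm\frac12|v-v_*|\sigma$. Our assumptions on the kernel are:
\begin{itemize}
\item[$\mathbf{(A1)}$] $\B=|v-v_*|^\gamma\, b\big(\frac{v-v_*}{|v-v_*|}\cdot\sigma\big)$ with $0\le\gamma\le1$.
\item[$\mathbf{(A2)}$] $0<b_0\le b\le b_1<\infty$ on $[-1,1]$.
\end{itemize}
Hard spheres correspond to $\gamma=1$ and constant $b$. We normalize the total mass to one, which only multiplies $b$ by a constant.

Let $Z_t=(X_t,V_t)$ be the flow of $\dot X=V$, $\dot V=-\nabla\Phi(X)$. It preserves Lebesgue measure and the functions
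\[
E:=\Phi(x)+\frac12|v|^2,\qquad \ell:=x\times v.
\]
Note that $E>1/2$ and $|\ell|\le CE^{1+\kappa}$.

\subsection{Admissible solutions}
The entropy and the entropy production are
\[
\mathscr H(F)=\int F\log F\,dz,\qquad
\mathscr D(F)=\frac14\int\B\,(F'F'_*-FF_*)\log\frac{F'F'_*}{FF_*}\,d\sigma dv_*dz.
\]
\begin{definition}\label{adm}
Let $F_0\ge0$ satisfy
\begin{equation}\label{data}
\int F_0\,dz=1,\qquad \int(E+|\log F_0|)F_0\,dz\le A.
\end{equation}
A nonnegative $F\in C([0,T];L^1(\R^6))$ is an \emph{admissible solution} on $[0,T]$ if the following hold.

$(1)$ For almost every $z$, the functions $Q^+(F,F)$ and $F\nu[F]$ are integrable along $t\mapsto(t,Z_tz)$, and
\[
F(t,Z_tz)=F_0(z)+\int_0^tQ(F,F)(t',Z_{t'}z)\,dt'.
\]

$(2)$ For every $t\in[0,T]$,
\[
\int F(t)\,dz=1,\qquad \int EF(t)\,dz\le\int EF_0\,dz,\qquad
\mathscr H(F(t))+\int_0^t\mathscr D(F)\,dt'\le\mathscr H(F_0).
\]
The solution is \emph{global} if it is admissible on every $[0,T]$.
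\end{definition}
\begin{remark}
These are the properties of the renormalized solutions of DiPerna and Lions \cite{DL1,DL2}. Their construction is written for $\Phi=0$ and extends in the usual way to a smooth force; see \cite[Part III]{Lions} for equations with a force. We neither reprove nor use this existence theory.
\end{remark}
Since $\int F|\log F|\le\mathscr H(F)+2\int EF+C$, an admissible solution satisfies
\begin{equation}\label{apriori}
\sup_{t\le T}\int(E+|\log F|)F\,dz+\int_0^T\mathscr D(F)\,dt\le C_A.
\end{equation}

\subsection{Equilibria and the centrifugal barrier}
By \cite{HJL}, the equilibria of mass one form the family
\[
\mathscr M=\{M_\beta:\beta>0\},\qquad M_\beta=e^{-\beta E}\Big/\int e^{-\beta E}dz.
\]
The rotating Maxwellian $e^{-\beta(E-\omega\cdot\ell)}$ also solves \eqref{BE}. Its spatial density is determined by the effective potential $\Phi-\frac12|\omega\times x|^2$. For small $\omega\ne0$ this potential has a well, separated by a barrier of height about $\kappa|\omega|^{-1/\kappa}$ from a region where it tends to $-\infty$. Our results say that the logarithm of the lifetime of a rotation is comparable to this height.

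\subsection{Related works}
We recall the results closest to ours.

$\bullet$ For large data, convergence to Maxwellians along sequences of times follows from compactness; see \cite{Des,Lions} for bounded or periodic domains and \cite{BC} for the confined BGK model. These arguments give no rate. Desvillettes and Villani \cite{DV} obtained rates for solutions with uniform smoothness, moment and positivity bounds. Lee \cite{Lee} recently obtained constructive rates on the torus for solutions of low regularity that obey a uniform weighted bound. Such bounds are not available for general solutions. In the present setting, uniform moment bounds are in fact false, by Corollary \ref{escape}.

$\bullet$ For linear confined equations, the special macroscopic modes and their attractivity are studied in \cite{CDHMMS}. Nonlinear stability in a harmonic potential was proved by Cao, He and Ji \cite{CHJ} for the Landau equation and by He and Ji \cite{HJ} for the cutoff Boltzmann equation. In both cases there is an exact Maxwellian solution with the prescribed conserved quantities, and the convergence is algebraic.

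$\bullet$ Our starting point is \cite{HJL}. It proves that solutions of the equation linearized at $M\in\mathscr M$ converge algebraically, in the norms $\|M^{-\lambda}f\|_{L^2}$ with $1/2<\lambda<1$, to the span of $M$, $EM$ and $\ell M$. The angular modes $\ell M$ are stationary, so the loss of rotation is invisible at the linear level.

$\bullet$ Truncated equilibria are used to model evaporation from traps of finite depth \cite{LRW}. Exponentially long-lived states near non-normalizable equilibria occur in Penrose's work on the Becker--D\"oring equations \cite{Pen}. The trap \eqref{Phi} has infinite depth, and the relevant barrier is created by the rotation itself.

\subsection{Main difficulties and contributions}
There are two independent parts.

\underline{(1). A rate for arbitrary weak solutions.}
A rotating Maxwellian is an exact solution in every bounded region. To exclude a rotation of size $\delta$, one must follow the solution out to the barrier, where its density is exponentially small in $\delta^{-1/\kappa}$. We show that an entropy production $\eps$ forces $F$ to agree with one rotating Maxwellian up to a power of $\eps$, outside a set whose measure is a power of $\eps$. Only \eqref{apriori} is used.

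\underline{(2). Stability without an equilibrium.}
For the converse bound we linearize at a truncated rotating state, which is not a solution. Its collision frequency degenerates at infinity and is not periodic along orbits. We obtain decay estimates that are uniform as the rotation tends to zero and that last for exponentially long times.

\subsection{Notation}
We write $B_r(u)$ for a ball in $\R^3$, $B_r=B_r(0)$, and $\jb x=(1+|x|^2)^{1/2}$. The measure of a set $S$ is $|S|$. We set
\[
\dist(F,\mathscr M)=\inf_{\beta>0}\|F-M_\beta\|_{L^1(\R^6)},\qquad
J(F)=\int\ell F\,dz,\qquad [y]_a=\max\{-a,\min\{y,a\}\}.
\]
The space of collision invariants is $\mathcal Q=\operatorname{span}\{1,v_1,v_2,v_3,|v|^2\}$, with a fixed norm $|\cdot|_{\mathcal Q}$. Positive constants $c,C$ may change from line to line and may always depend on $p$ and $\B$. We write $f\sim g$ when $cg\le f\le Cg$.

\subsection{Main results}
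\subsubsection{Relaxation of arbitrary solutions}
\begin{theorem}[Logarithmic relaxation]\label{main1}
For every $A$ there is $C>0$ such that every admissible solution on $[0,T]$ with datum as in \eqref{data} satisfies
\begin{equation}\label{occupation}
\big|\{t\in[0,T]:\dist(F(t),\mathscr M)>\delta\}\big|\le\exp\big(C\delta^{-1/\kappa}\big),\qquad0<\delta\le1.
\end{equation}
In particular, if $T\ge2$,
\begin{equation}\label{average}
\frac1T\int_0^T\dist(F(t),\mathscr M)\,dt\le C(\log T)^{-\kappa}.
\end{equation}
If $F$ is global, then $\dist(F(t),\mathscr M)\to0$ as $t\to\infty$.
\end{theorem}

\subsubsection{Metastability and sharpness}
\begin{theorem}[Lifetime of a rotating state]\label{main2}
Let $M\in\mathscr M$. There are $\eps_0,\delta_0,c,C>0$ with the following property. Suppose that $F_0$ has mass one,
\[
|F_0-M|\le\eps M\quad\text{with }\eps\le\eps_0,\qquad J:=J(F_0)\ne0,
\]
and set $T_J=\exp(c|J|^{-1/\kappa})$. Then \eqref{BE} has exactly one admissible solution on $[0,T_J]$. It conserves energy and angular momentum, and
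\begin{equation}\label{toN}
\|F(t)-N\|_{L^1}\le C\eps(1+t)^{-1/20},\qquad0\le t\le T_J,
\end{equation}
where
\begin{equation}\label{defN}
N=\exp\big(\alpha-\beta E+\beta[\omega\cdot\ell]_{\delta_0E}\big),\qquad|\omega|\sim|J|,
\end{equation}
has the mass, energy and angular momentum of $F_0$. Moreover,
\begin{equation}\label{plateau}
c|J|<\dist(F(t),\mathscr M)\le C|J|\qquad\text{for }|J|^{-20}\le t\le T_J.
\end{equation}
\end{theorem}

\begin{remark}\label{sharp}
For every datum in Theorem \ref{main2} and every global admissible solution issued from it, the two theorems give
\[
\log\big|\{t\ge0:\dist(F(t),\mathscr M)>c|J|\}\big|\sim|J|^{-2p/(2-p)}.
\]
The data $F_0=(1+\eps\tanh\ell_3)M$ satisfy \eqref{data} with a fixed $A$ and have $|J|\sim\eps$. Taking $\eps\sim\delta$, respectively $\eps\sim(\log T)^{-\kappa}$, shows that \eqref{occupation} and \eqref{average} are optimal up to the value of $C$.
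\end{remark}

\subsubsection{Escape of angular momentum and instability}
\begin{corollary}\label{escape}
Let $F$ be a global admissible solution with $\ell F_0\in L^1$ and $J=J(F_0)\ne0$.

$(1)$ If $F$ conserves angular momentum, then for every $R>0$ and $q>\frac12+\frac1p$,
\[
\lim_{t\to\infty}\int_{|x|>R}\ell F(t)\,dz=J,\qquad\lim_{t\to\infty}\int E^qF(t)\,dz=\infty.
\]

$(2)$ Without this assumption, for every $M\in\mathscr M$ and $0<\lambda<1$,
\[
\sup_{t\ge0}\|M^{-\lambda}(F(t)-M)\|_{L^2}=\infty.
\]
\end{corollary}
The data of Remark \ref{sharp} are arbitrarily close to $M$ in these norms. Hence $M$ is nonlinearly unstable in the spaces of \cite{HJL}.

\begin{remark}
We do not prove that the temperature converges, or that no energy is lost in the limit. By lower semicontinuity, every limit point $M_\beta$ has energy and entropy at most those of $F_0$. The constants in the exponents of the two theorems are not claimed to agree, and some constants are obtained by compactness.
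\end{remark}

\subsection{Ideas and strategies}
The proofs have four steps.

\underline{(1). Local Maxwellians.}
The entropy production controls the distance from $\sqrt{F(t,x,\cdot)}$ to the Gaussians. The underlying inequality is invariant under translations and dilations, so it needs no bound on the local temperature. We prove it by the method of Bianchi and Egnell \cite{BE}. The projection used there, and its link with Strichartz estimates, come from \cite{HZ,BBJP}; see \cite{GN} for related stability inequalities.

\underline{(2). From local to global Maxwellians.}
As in \cite{GSR}, $\sqrt F$ is almost constant along characteristics. Hence the local parameters can be recovered by least squares from the data at an earlier time, and this recovery is smooth in $(t,x)$. Smoothness lets us identify a rotating Maxwellian near the origin. Radial orbits then carry this information to the far field.

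\underline{(3). Weights for the rotating state.}
We add a very flat tail to a Gaussian weight in the rotating frame. As in \cite{HJ} and the works cited there, the Gaussian exponents decrease in time. The virial identity gives damping at high energy, which is the weight-transfer idea of \cite{HJL}. A recurrence estimate replaces periodicity of the collision frequency.

\underline{(4). Bounded energies.}
The remaining part of the linear estimate follows from a Liouville theorem. The required compactness comes from velocity averaging and from the change of variables of Vidav \cite{Vid} and Guo \cite{Guo}.

\subsection{Organization of the paper}
Section 2 contains the functional inequalities, and Section 3 proves Theorem \ref{main1}. Sections 4 and 5 give the weighted and linear estimates around \eqref{defN}. Section 6 proves Theorem \ref{main2} and Corollary \ref{escape}. Two auxiliary lemmas are in the appendix.

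\section{Entropy production and the distance to local Maxwellians}
In this section $\|\cdot\|$ is the norm of $L^2(\R^3)$ or $L^2(\R^6)$.

\subsection{The collision projection}
Let $\mathcal G$ consist of $0$ and the functions $e^q\in L^2$ with $q\in\mathcal Q$. A bounded sequence in $\mathcal G$ has a subsequence that converges strongly in $\mathcal G$ or weakly to zero. Thus every $h\in L^2$ has a nearest point $m\in\mathcal G$, and $\|m\|\le\|h\|$ because $\mathcal G$ is a cone. The operator
\[
P\Psi(v,v_*)=\frac1{4\pi}\int_{\mathbb S^2}\Psi(v',v'_*)\,d\sigma
\]
is the orthogonal projection onto functions of $v+v_*$ and $|v-v_*|$. It commutes with multiplication by functions of $|v-v_*|$. Put $P^\perp=1-P$. We use three classical facts.

(F1) If $0\le h\in L^2$ and $P^\perp(h\otimes h)=0$, then $h\in\mathcal G$. This is Boltzmann's characterization of Maxwellians \cite{CIP}, applied to $e^{-|v|^2}h^2$.

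(F2) Let $\mu$ be a Maxwellian. Under (A1)--(A2), the operator $f\mapsto Q(\mu,f)+Q(f,\mu)$ on $L^2(\mu^{-1}dv)$ is $-\nu[\mu]$ plus a compact operator. It is nonpositive, has kernel $\mu\mathcal Q$, and has a spectral gap \cite{Grad,CIP}. For the constant kernel and $0\ne m\in\mathcal G$, this says that $w\mapsto P(m\otimes w)=P(w\otimes m)$ is compact, and that
\begin{equation}\label{gap}
\|P^\perp(m\otimes w+w\otimes m)\|\ge c\|m\|\|w\|\qquad\text{for }w\perp m\mathcal Q.
\end{equation}
By translation and dilation, $c$ does not depend on $m$.

(F3) The function $u(t,x)=\int e^{i(x\cdot v+t|v|^2)}h(v)\,dv$ satisfies $\|u\|_{L^{10/3}(\R^4)}\le C\|h\|$; see \cite{Str}. Plancherel's theorem for $u^2$, together with $|u|\le\|h\|_{L^1}$, gives
\begin{equation}\label{stri}
\int|v-v_*|\,|P(h\otimes h)|^2\,dvdv_*=c\|u\|_{L^4}^4\le C\|h\|_{L^1}^{2/3}\|h\|^{10/3}.
\end{equation}

\begin{lemma}[Non-concentration]\label{cap}
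For $h\in L^2$, $u\in\R^3$ and $0<r\le d/2$,
\[
\|h\|_{L^2(B_r(u))}\|h\|_{L^2(B_d(u)^c)}\le\|\one_{|v-v_*|\ge d/2}P^\perp(h\otimes h)\|+C\frac rd\|h\|^2.
\]
\end{lemma}
\begin{proof}
The set $S=B_r(u)\times B_d(u)^c$ lies in $\{|v-v_*|\ge d/2\}$. A ball of radius $r$ covers at most a fraction $Cr^2/d^2$ of a sphere of radius at least $d/4$. Thus $P\one_S\le Cr^2/d^2$, and
\[
\|\one_SP(h\otimes h)\|^2=\int(P\one_S)|P(h\otimes h)|^2\le Cr^2d^{-2}\|h\|^4.
\]
The left side of the lemma equals $\|\one_S\,h\otimes h\|$.
\end{proof}

\subsection{Stability of Gaussians}
\begin{lemma}\label{gauss}
There is $C>0$ such that every $0\le h\in L^2$ satisfies
\[
\|h\|\inf_{m\in\mathcal G}\|h-m\|\le C\|P^\perp(h\otimes h)\|.
\]
\end{lemma}
\begin{proof}
Otherwise there are $h_j\ge0$ with $\|h_j\|=1$ and $\|P^\perp(h_j\otimes h_j)\|=o(d_j)$, where $d_j\in(0,1]$ is the distance from $h_j$ to $\mathcal G$.

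\underline{Step 1: $d_j\to0$ along a subsequence.}
After translations and unitary dilations we may assume
\[
\sup_u\int_{B_1(u)}h_j^2=\int_{B_1}h_j^2=\frac12.
\]
For fixed $r\le1/2$ and $d\ge2$, Lemma \ref{cap} gives
\[
\|\one_{|v-v_*|\le r}\,h_j\otimes h_j\|\le\sup_u\|h_j\|_{L^2(B_r(u))}\le Cr+o(1),\qquad
\|h_j\|_{L^2(B_d^c)}\le C/d+o(1).
\]
Fix $r$ small and $d$ large, and put $k_j=\one_{B_d}h_j$. Then $\|\one_{|v-v_*|>r}P(k_j\otimes k_j)\|\ge1/2$ for large $j$. By \eqref{stri}, $\int_{B_d}h_j\ge c$. Hence a subsequence converges weakly to some $m\ne0$. Since $h_j\otimes h_j\rightharpoonup m\otimes m$, (F1) gives $m\in\mathcal G$.

Set $w_j=h_j-m$. By the compactness in (F2),
\[
P(h_j\otimes h_j)=m\otimes m+P(w_j\otimes w_j)+o(1).
\]
The two terms on the right are asymptotically orthogonal, so $1\le\|m\|^4+(1-\|m\|^2)^2$. This forces $\|m\|=1$, and $h_j\to m$ strongly.

\underline{Step 2: Linearization.}
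Now write $h_j=m_j+w_j$, where $m_j$ is a nearest point of $\mathcal G$. Then $\|m_j\|\to1$, $\|w_j\|=d_j$ and $w_j\perp m_j\mathcal Q$. By \eqref{gap}, $\|P^\perp(h_j\otimes h_j)\|\ge c\|m_j\|d_j-d_j^2$, a contradiction.
\end{proof}

For $\gamma>0$ the kernel vanishes at $v=v_*$. The next lemma allows for this.
\begin{lemma}\label{local}
Let $0\le h\in L^2$, $\rho=\|h\|^2$ and $\mathfrak d=\int\min\{1,|v-v_*|\}|P^\perp(h\otimes h)|^2$. There is $m\in\mathcal G$ with $\|m\|\le\|h\|$ such that
\[
\|h-m\|_{L^1(B_R)}\le CR^{3/2}\rho^{1/4}\mathfrak d^{1/8}\qquad\text{for all }R\ge1.
\]
\end{lemma}
\begin{proof}
By homogeneity let $\rho=1$, and put $r=\mathfrak d^{1/4}$. If $r=0$ use (F1), and if $r\ge1/4$ take $m=0$. Let $0<r<1/4$.

Suppose that $\int_{B_r(u)}h^2\ge1/2$ for some $u$. Lemma \ref{cap} with $d=\sqrt r$ gives $\|h\|_{L^2(B_d(u)^c)}\le C\sqrt r$. Also $\|h\|_{L^1(B_d(u))}\le Cr^{3/4}$. So $m=0$ works.

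Otherwise, Lemma \ref{cap} with radii $r^2$ and $r$ gives $\|h\|_{L^2(B_{r^2}(u))}\le Cr$ for all $u$. Splitting at $|v-v_*|=r^2$, we find
\[
\|P^\perp(h\otimes h)\|\le\|\one_{|v-v_*|\le r^2}\,h\otimes h\|+r^{-1}\mathfrak d^{1/2}\le Cr.
\]
By Lemma \ref{gauss}, a nearest point $m$ satisfies $\|h-m\|\le Cr$.
\end{proof}

\section{Logarithmic relaxation of admissible solutions}
Constants in this section may depend on $A$. Our goal is the following statement.
\begin{proposition}[Quantitative rigidity]\label{rigid}
Let $\Lambda\ge1$, and let $F$ be admissible on an interval containing $[t,t+\Lambda]$. Then
\[
\int_t^{t+\Lambda}\mathscr D(F)\,dt'\le e^{-\Lambda}\quad\Longrightarrow\quad\dist(F(t),\mathscr M)\le C\Lambda^{-\kappa}.
\]
\end{proposition}
We argue by contradiction. After time translations, there is a sequence of solutions on $[0,\Lambda]$ that have mass one and satisfy \eqref{apriori} and
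\[
\int_0^\Lambda\mathscr D(F)\,dt\le\eps:=e^{-\Lambda},\qquad\Lambda^\kappa\dist(F(0),\mathscr M)\to\infty.
\]
We omit the index of the sequence. Necessarily $\Lambda\to\infty$, and we can choose $R\to\infty$ with
\begin{equation}\label{choiceR}
R^p=o(\Lambda),\qquad R^{p\kappa}\dist(F(0),\mathscr M)\to\infty.
\end{equation}
A quantity is called \emph{negligible} if it is $O(e^{-a\Lambda})$ along the sequence for some $a>0$. This property survives taking positive powers and multiplying by $e^{o(\Lambda)}$. A set is negligible if its measure is. By Chebyshev's inequality, a function with negligible $L^1$ norm is uniformly negligible outside a negligible set. Since $\|\sqrt{F(t)}\|_{L^2}=1$, the integral of $\sqrt F$ over a negligible set is negligible.

We also use the Remez inequality \cite{BG} for polynomials of degree two: if $r\ge1$ and $S\subset B_r$, then
\begin{equation}\label{remez}
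|q|_{\mathcal Q}\le C\big(r^3/|S|\big)^2\sup_S|q|,\qquad q\in\mathcal Q.
\end{equation}

\subsection{Approximate transport and approximate local equilibrium}
Put $h=\sqrt F$ and $\Omega=\{E\le\Lambda\}$. This set is invariant under the flow, and its measure is at most a power of $\Lambda$.
\begin{lemma}\label{approx}
The quantities
\begin{equation}\label{transp}
\int_0^\Lambda\big\|\D\sqrt{F+\eps}\big\|_{L^1(\Omega)}dt,\qquad
\sup_{t,t'\in[0,\Lambda]}\|h(t)\circ Z_{t-t'}-h(t')\|_{L^1(\Omega)}
\end{equation}
are negligible. There is a measurable $m$ with $m(t,x,\cdot)\in\mathcal G$ and $\|m(t,x,\cdot)\|_{L^2}\le2\|h(t,x,\cdot)\|_{L^2}$ such that
\begin{equation}\label{locmax}
\int_0^\Lambda\|h(t)-m(t)\|_{L^1(\Omega)}\,dt\quad\text{is negligible.}
\end{equation}
\end{lemma}
\begin{proof}
Let $\mathsf e=\int\B(h'h'_*-hh_*)^2d\sigma dv_*$. Since $(a-b)\log(a/b)\ge4(\sqrt a-\sqrt b)^2$, we have $\int_0^\Lambda\!\int\mathsf e\,dzdt\le\eps$. The identity $a^2-b^2=(a-b)^2+2b(a-b)$ gives $|Q(F,F)|\le\mathsf e+2h\sqrt{\nu[F]\mathsf e}$. By the chain rule along characteristics,
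\[
\big|\D\sqrt{F+\eps}\big|\le\frac{\mathsf e}{2\sqrt\eps}+\sqrt{\nu[F]\mathsf e}.
\]
As $\int_\Omega\nu[F]\,dz\le C\Lambda^2$, the first quantity in \eqref{transp} is at most $C\Lambda^{3/2}\sqrt\eps$. The bound on the second follows because $|\sqrt{F+\eps}-h|\le\sqrt\eps$.

Apply Lemma \ref{local} to $h(t,x,\cdot)$. By (A1)--(A2), $\mathfrak d(t,x)\le C\int\mathsf e\,dv$. Choosing $m$ in a countable dense subset of $\mathcal G$ that contains $0$ makes it measurable, at the cost of the factor $2$ and of an extra error $\eps$. H\"older's inequality in $(t,x)$ gives \eqref{locmax}.
\end{proof}
Outside a negligible set of times, $\|h(t)-m(t)\|_{L^1(\Omega)}$ is uniformly negligible. We call these times \emph{good}.

\subsection{A rotating Maxwellian near the origin}
\begin{lemma}\label{core}
There are a good time $t_1\in[0,2]$ and bounded parameters $(\alpha,\beta,\omega)\in\R\times\R\times\R^3$ such that, with
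\[
G=\exp(\alpha-\beta E+\omega\cdot\ell),
\]
the quantity $|\log m(t_1,x,\cdot)-\frac12\log G(x,\cdot)|_{\mathcal Q}$ is negligible for $x\in B_{1/2}$ outside a negligible set.
\end{lemma}
\begin{proof}
\underline{Step 1: A non-degenerate source.}
Fix a good time $t_0\in[0,1]$. By \eqref{apriori}, there is a constant $A_1$ such that the set $\{E\le A_1,\ A_1^{-1}\le h(t_0)\le A_1\}$ carries half of the mass. Its measure is therefore at least $1/(2A_1^2)$. Since $t_0$ is good, Fubini's theorem gives a set $S\subset B_C$ with $|S|\ge c$ and the following property. For $y\in S$, the function $|\log m(t_0,y,\cdot)|$ is at most $\log(2A_1)$ on a subset of $B_C$ of measure at least $c$. By \eqref{remez},
\begin{equation}\label{source}
|\log m(t_0,y,\cdot)|_{\mathcal Q}\le C,\qquad y\in S.
\end{equation}

\underline{Step 2: Smooth reconstruction.}
Let $U=[t_0+\frac12,t_0+1]\times\overline{B_1}$. Since $|\nabla^2\Phi|\le1$, the linearized flow satisfies
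\[
|\partial_vX_{-\tau}+\tau\,\mathrm{Id}|\le\sinh\tau-\tau\le\tau/5,\qquad0\le\tau\le1.
\]
For $(t,x)\in U$, the map $v\mapsto X_{t_0-t}(x,v)$ is thus a uniformly bi-Lipschitz diffeomorphism of $\R^3$. Define smooth functions $w(t,x,y)$ and $w_0(t,x,y)$ by $Z_{t_0-t}(x,w)=(y,w_0)$, and put
\[
\phi(t,x,y)=\log m(t_0,y,w_0(t,x,y)),\qquad y\in S.
\]
By \eqref{source}, $\phi$ and each of its derivatives in $(t,x)$ are bounded. Lemma \ref{approx} and the change of variables $v=w(t,x,y)$ show that
\begin{equation}\label{link}
\int_U\int_S\big|m(t,x,w(t,x,y))-e^{\phi(t,x,y)}\big|\,dydxdt\quad\text{is negligible.}
\end{equation}
Let $q(t,x,\cdot)\in\mathcal Q$ minimize $\|q(w(t,x,\cdot))-\phi(t,x,\cdot)\|_{L^2(S)}$. By \eqref{remez} and Chebyshev's inequality, the Gram matrix of this problem is uniformly positive definite. Derivatives in $(t,x)$ act only on $w$ and $\phi$. Hence the coefficients of $q$ are bounded in every $C^k(U)$, uniformly along the sequence.

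Fix $(t,x)\in U$ outside a negligible set. By \eqref{link}, $\log m(t,x,w)-\phi$ is negligible for $y$ outside a negligible subset of $S$. Then $|\log m(t,x,\cdot)|_{\mathcal Q}\le C$ by \eqref{remez}, so this difference is also negligible in $L^2(S)$. Comparing with the minimizer, we obtain that
\begin{equation}\label{mq}
|\log m(t,x,\cdot)-q(t,x,\cdot)|_{\mathcal Q}\ \text{ is negligible outside a negligible subset of }U.
\end{equation}

\underline{Step 3: Identification.}
By \eqref{locmax} and \eqref{mq}, $\sqrt{F+\eps}-e^q$ is negligible in $L^1(U\times B_1)$. By \eqref{transp}, the norm $\eta$ of $\D e^q$ in the dual of $C^1_c$ is therefore negligible. On the other hand, $\D e^q$ is bounded in every $C^k$. Mollifying at scale $r$ gives $|\partial^k\D e^q|\le C_k(r+\eta r^{-k-8})$ on compact subsets of the interior. We choose $r=\eta^{1/(k+9)}$. It follows that the coefficients of the polynomial $v\mapsto\D q$ are negligible in every $C^k(U')$, where $U'=[t_0+\frac58,t_0+\frac78]\times\overline{B_{1/2}}$.

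By Lemma \ref{linrigid}, $q$ differs on $U'$ by a negligible amount from an element $\frac12\log G$ of $\operatorname{span}\{1,E,\ell_1,\ell_2,\ell_3\}$. Its parameters are bounded because $q$ is. Finally, choose a good time $t_1$ in $[t_0+\frac58,t_0+\frac78]$ at which the exceptional set in \eqref{mq} has a negligible section.
\end{proof}

\subsection{Propagation to the far field}
\begin{lemma}\label{far}
There are a good time $t_2$ and a negligible set $\mathcal N\subset B_R$ such that $m(t_2)/\sqrt G-1$ is uniformly negligible on $\Omega\cap\{x\in B_R\setminus\mathcal N\}$.
\end{lemma}
\begin{proof}
Choose a good time $t_2=t_1+\tau$ with $R^{1-p/2}\le\tau\le2R^{1-p/2}$. Note that $\tau=o(\Lambda)$.

Consider a particle that leaves the origin with speed $a=A_2R^{p/2}$. Up to time $\tau$ it stays in $\overline{B_{2A_2R}}$. There $\Phi\le CA_2^pR^p\le a^2/4$ if the constant $A_2$ is large, because $p<2$. So its speed stays above $a/2$, and at time $\tau$ it lies outside $B_R$. By the intermediate value theorem, every $x\in B_R$ equals $X_\tau(0,v_x)$ for some $|v_x|\le a$.

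Let $\Sigma=B_{1/2}\times B_{a+1}\subset\Omega$. The map $Z_{-\tau}$ has Lipschitz constant at most $e^\tau$. Hence, for every $x\in B_R$, the section $\{v:(x,v)\in Z_\tau\Sigma\}$ contains a ball of radius $e^{-\tau}/2=e^{-o(\Lambda)}$.

On $\Sigma$ we have $|\log G|\le CR^p=o(\Lambda)$. So Lemma \ref{core} shows that $h(t_1)-\sqrt G$ is negligible in $L^1(\Sigma)$. The function $G$ is invariant under the flow. By \eqref{transp} and the choice of $t_2$, the function $m(t_2)/\sqrt G-1$ is negligible in $L^1(Z_\tau\Sigma)$. For $x\in B_R$ outside a negligible set $\mathcal N$, it is then uniformly negligible on half of the ball found above. By \eqref{remez} with $r=\sqrt{2\Lambda}$, the quantity $|\log m(t_2,x,\cdot)-\frac12\log G(x,\cdot)|_{\mathcal Q}$ is negligible. This proves the lemma.
\end{proof}

\subsection{Proof of the relaxation theorem}
\begin{proof}[Proof of Proposition \ref{rigid}]
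Since $\int m(t_2)^2dz\le4$, Lemma \ref{far} gives
\begin{equation}\label{massG}
\int_{\Omega\cap\{x\in B_R\setminus\mathcal N\}}G\,dz\le8.
\end{equation}
We have $G(x,v)+G(x,-v)\ge2e^{\alpha-\beta E}$. Restricting \eqref{massG} to $B_1\times B_r$, with $r$ fixed but arbitrary, shows that $\liminf\beta>0$.

If $\omega\ne0$, take $x_0\perp\omega$ with $|x_0|=R/2$, and $v_0$ in the direction of $\omega\times x_0$ with $|v_0|=R^{p/2}$. On the unit ball around $(x_0,v_0)$ we have $\log G\ge\frac14|\omega|R^{1+p/2}-CR^p$. Thus \eqref{massG} implies
\begin{equation}\label{omegasmall}
|\omega|\le CR^{p/2-1}=CR^{-p\kappa}.
\end{equation}

Let $\Omega'=\{E\le c_1R^p\}$. If $c_1$ is a small constant, then on $\Omega'$ we have $|x|<R$ and $|\omega\cdot\ell|\le C|\omega|E^{1+\kappa}\le\beta E/2$. Hence $G\le C$ there, and
\[
\int_{\Omega'}|G-e^{\alpha-\beta E}|\,dz\le\int|\omega||\ell|e^{\alpha-\beta E/2}dz\le CR^{-p\kappa}.
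\]
By Lemma \ref{far}, $h(t_2)-\sqrt G$ is negligible in $L^1(\Omega')$. By \eqref{transp}, so is $h(0)-\sqrt G$. Thus $F(0)-G$ is uniformly negligible on $\Omega'$ outside a set $\mathcal N'$ with $|\mathcal N'|\le e^{-a\Lambda}$ for some $a>0$. Splitting at $F(0)=e^{a\Lambda/2}$ and using \eqref{apriori}, we get $\int_{\mathcal N'}F(0)\,dz=O(1/\Lambda)$. Outside $\Omega'$, both $F(0)$ and $e^{\alpha-\beta E}$ have mass $O(R^{-p})$. Altogether,
\[
\|F(0)-e^{\alpha-\beta E}\|_{L^1}=O(R^{-p\kappa}).
\]
Normalizing the mass of $e^{\alpha-\beta E}$ at most doubles the left side. This contradicts \eqref{choiceR}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main1}]
Let $\Lambda=C'\delta^{-1/\kappa}$ with $C'$ large. If $t\le T-\Lambda$ and $\dist(F(t),\mathscr M)>\delta$, then $\int_t^{t+\Lambda}\mathscr D(F)>e^{-\Lambda}$ by Proposition \ref{rigid}. By Fubini's theorem and \eqref{apriori}, the set in \eqref{occupation} has measure at most $\Lambda+C_A\Lambda e^\Lambda$. This proves \eqref{occupation}. For large $T$, the choice $C\delta^{-1/\kappa}=\frac12\log T$ gives \eqref{average}; for bounded $T$ it is trivial. If $F$ is global, then $\int_t^\infty\mathscr D(F)\to0$, so Proposition \ref{rigid} applies with any fixed $\Lambda$ for all large $t$.
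\end{proof}

\section{Truncated rotating states and weighted estimates}
From now on $M=M_1=e^{\alpha_0-E}$. The case $M=M_{\beta_0}$ reduces to this one through the variables $t/\sqrt{\beta_0}$ and $\sqrt{\beta_0}\,v$. This multiplies $\Phi$ and $b$ by constants, which affects only the constants in Sections 4--7.

\subsection{The perturbation equation and the weights}
Let $k\ge1$ be a constant to be fixed at the end of this section, and let $\delta_0=10^{-4}/k$. We take $(\alpha,\beta,\omega)$ with $\omega\ne0$ sufficiently close to $(\alpha_0,1,0)$, depending on $k$. \emph{The constants in Lemmas \ref{orbit}--\ref{duhamel} are independent of $k$ and of $(\alpha,\beta,\omega)$.} Write \eqref{defN} as
\[
N=e^{\alpha-H},\qquad H=\beta\big(E-[\omega\cdot\ell]_{\delta_0E}\big),\qquad|H-E|\le3\delta_0E.
\]
The functions $H$ and $N$ are invariant under the flow.

Let $\Lambda$ be the largest number such that $|\omega||x|\le\delta_0\sqrt{2\Phi(x)}$ on the \emph{core} $\mathcal C=\{\Phi\le\Lambda\}$. Then $\Lambda\sim(\delta_0/|\omega|)^{1/\kappa}$ is large. For $x\in\mathcal C$ we have $|\omega\cdot\ell|\le\delta_0E$ for all $v$. So in the core $N$ is an exact local Maxwellian:
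\[
e^{-H}=n(x)e^{-\beta|v-u|^2/2},\qquad u=\omega\times x,\qquad n=e^{-\beta(\Phi-|u|^2/2)},\qquad e^{-1.001\Phi}\le n\le e^{-0.999\Phi}.
\]
Put $N^o=\one_{\mathcal C^c}N$. The function $F=N+f$ solves \eqref{BE} if and only if
\begin{equation}\label{pert}
\D f+\nu f=Kf+Q(f+N^o,f+N^o),
\end{equation}
where
\[
\nu=\one_{\mathcal C}\,\nu[N]\sim\one_{\mathcal C}\,n\jb{v-u}^\gamma,\qquad
Kf=\one_{\mathcal C}\big(Q^+(N,f)+Q^+(f,N)-N\nu[f]\big).
\]
We fix the numbers
\[
s=0.05,\qquad\eta=0.001,\qquad\lambda=0.956,\qquad\lambda'=0.955,\qquad T=e^{\Lambda/10}.
\]
For $0\le t\le T$ let $\theta(t)=\eta(1+t)^{-\eta}$ and
\[
W=W_1+W_2,\qquad W_1=(1+t)^{-s}e^{-(\lambda+\theta)H},\qquad
W_2=\exp\Big(-\big(\tfrac14+\theta\big)\Lambda-(k+\theta)\frac E\Lambda\Big).
\]
Comparing exponents gives
\begin{gather}
W_2\le e^{-\Lambda/10}W_1\ \text{ if }E\le\Lambda/8,\qquad W_1\le e^{-0.9E}\le e^{-E/2}W_2\ \text{ if }E\ge\Lambda,\label{compare}\\
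\partial_tW_2=|\theta'|(\Lambda+E/\Lambda)W_2\ge2|\theta'|\sqrt E\,W_2,\qquad|\theta'|\ge e^{-\Lambda/9}.\label{dtW}
\end{gather}

\subsection{Damping along orbits}
An orbit with $E\le\Lambda$ stays in the core.
\begin{lemma}[Recurrence and virial bounds]\label{orbit}
If $z=(x,v)$ has energy $E\le\Lambda$, then for all $t\ge0$,
\begin{align}
\int_0^t\nu(Z_\tau z)\,d\tau&\ge cE^{-3}\,t\,n(x),\label{rec}\\
\int_0^t\nu(Z_\tau z)\,d\tau&\ge c\,t\,e^{-0.7E}-C.\label{vir}
\end{align}
\end{lemma}
\begin{proof}
The function $y=|X|^2/2$ solves $\ddot y=2E-g(y)$, where $g=2\Phi+x\cdot\nabla\Phi$. On the orbit, $g'(y)\ge c\jb x^{p-2}\ge c/E$. Sturm's comparison theorem, applied to $\dot y$, shows that the zeros of $\dot y$ are at most $C\sqrt E$ apart. The function $y$ is symmetric about each such zero, so it has a period $\tau_0\in[1,C\sqrt E]$, not necessarily minimal.

Averaging the equation for $y$ over a period shows that the mean of $\Phi$ is at most $\frac2{p+2}E+C\le\frac23E+C$. By Jensen's inequality, the mean of $e^{-1.001\Phi}$ is at least $ce^{-0.7E}$. As $\nu\ge cn$, this gives \eqref{vir}.

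The quantities $|X|$, $|V|$ and $X\cdot V$ all have period $\tau_0$. Hence $Z_{\tau_0}z=(Ox,Ov)$ for a rotation $O$, and $X_{i\tau_0}(z)=O^ix$. On the orbit, $|\frac d{dt}\log n(X_t)|\le CE$. Moreover, $|\log n(O^ix)-\log n(x)|\le C$ whenever the angle of $O^i$ is at most $1/E$, because $|\omega|^2|x|^2\le E$. By the pigeonhole principle on the circle, this condition holds for at least $cm/E$ of the indices $0\le i<m$. Each such index contributes at least $cn(x)/E$ to the integral over $[i\tau_0,(i+1)\tau_0]$. Taking $m=\lfloor t/\tau_0\rfloor$ proves \eqref{rec} for $t\ge\tau_0$. For $t<\tau_0$ the integral is at least $cn(x)\min\{t,1/E\}$, which also suffices.
\end{proof}

\subsection{Collision estimates}
For $\mu>0$, $g\ge0$ and $e_\mu=e^{-\mu|v|^2}$ we have
\begin{equation}\label{carleman}
Q^+(g,e_\mu)(v)+Q^+(e_\mu,g)(v)\le\frac C\mu\int g(w)\min\big\{1,e^{\mu(|w|^2-|v|^2)}\big\}|v-w|^{\gamma-2}dw.
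\end{equation}
Indeed, by (A2) and Carleman's representation \cite{Vil}, both terms are bounded by
\[
C\int\frac{g(w)}{|v-w|}\int_{v+(v-w)^\perp}|v'-w|^{\gamma-1}e^{-\mu|v'|^2}dv'\,dw.
\]
On this plane $|v'-w|\ge|v-w|$, and its squared distance from the origin is at least $|v|^2-|w|^2$.

Write $\mathsf K(f,g)=Q^+(f,g)+Q^+(g,f)+f\nu[g]$, so that $|Kf|\le\one_{\mathcal C}\mathsf K(N,|f|)$.
\begin{lemma}\label{collision}
We have
\begin{align}
\one_{\mathcal C}\mathsf K(N,W)&\le C\big(E^{-1}\nu W_1+k^{-1}\nu W_2+e^{-0.8E}W\big),\label{Kbound}\\
Q^+(W,W)+W\nu[W]&\le C\big(\partial_tW_2+\zeta W\big),\qquad\zeta:=\one_{\mathcal C}(1+t)^{-s}n^{\lambda'}\jb{v-u}^\gamma.\label{Qbound}
\end{align}
Also $\one_{\mathcal C}\mathsf K(N,W)\le C\Lambda^2W$.
\end{lemma}
\begin{proof}
Let $x\in\mathcal C$. In the variable $v-u$, both $N$ and $W_1$ are centered Gaussians, and $\lambda+\theta\le0.957$. So \eqref{carleman} and a direct bound for $N\nu[W_1]$ give
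\begin{equation}\label{K1}
\mathsf K(N,W_1)\le Cn\jb{v-u}^{\gamma-2}W_1.
\end{equation}
Next, $W_2$ is a multiple of $e_\mu$, where $\mu=(k+\theta)/(2\Lambda)$ is small and $\mu|u|^2\le1$. Thus $e^{\mu|v|^2}\le Ce^{2\mu|v-u|^2}$, and
\[
\nu[W_2]\le C\mu^{-2}\jb{v-u}^\gamma e^{2\mu|v-u|^2}W_2.
\]
Together with \eqref{carleman}, this gives, for $0.9\le a\le1$,
\begin{equation}\label{K2}
\mathsf K(e^{-aH},W_2)\le Cn^a\jb{v-u}^\gamma(\xi+\xi^2)W_2,\qquad\xi:=\frac\Lambda{k\jb{v-u}^2}.
\end{equation}
These two bounds prove the last assertion. We also note that $(\Lambda/E+\Lambda^2/E^2)W_2\le CW$ by \eqref{compare}.

Suppose that $|v-u|^2\ge E/100$. Then \eqref{K1} is at most $CE^{-1}\nu W_1$. If $E\ge\Lambda/8$, then $\xi+\xi^2\le C/k$. If $E\le\Lambda/8$, then $(\xi+\xi^2)W_2\le CE^{-1}W_1$ by \eqref{compare}. Suppose instead that $|v-u|^2<E/100$. Then $\Phi\ge0.99E$, and $\mathsf K(N,W)\le CnE^3W\le Ce^{-0.8E}W$. This proves \eqref{Kbound}.

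For all $x$, the function $W_2$ is a Maxwellian in $v$. By \eqref{dtW},
\[
Q^+(W_2,W_2)=W_2\nu[W_2]\le C\Lambda^2e^{-\Lambda/4}\sqrt E\,W_2\le C\partial_tW_2.
\]
This proves \eqref{Qbound} outside the core, where $W\le2W_2$. In the core, $Q^+(W_1,W_1)=W_1\nu[W_1]$ and $\nu[W_1]\le C\zeta$. The remaining term is $\mathsf K(W_1,W_2)$. Since $E\le C\Phi\jb{v-u}^2$, we have $\xi\le C\Phi\Lambda/E$, and so $(\xi+\xi^2)W_2\le C\Phi^2W$. We conclude by \eqref{K2} and $\Phi^2n^\lambda\le Cn^{\lambda'}$.
\end{proof}

\subsection{Duhamel estimates}
Define
\[
\I[g](t,z)=\int_0^t\exp\Big(-\int_{t'}^t\nu(Z_{\tau-t}z)\,d\tau\Big)g(t',Z_{t'-t}z)\,dt',\qquad
\mathcal Sf_0=\exp\Big(-\int_0^t\nu(Z_{\tau-t}z)\,d\tau\Big)f_0(Z_{-t}z).
\]
\begin{lemma}\label{duhamel}
On $[0,T]\times\R^6$,
\begin{align}
\mathcal S[e^{-0.999E}]&\le CW,\label{I0}\\
\I[\one_{\mathcal C}\mathsf K(N,W)]&\le C_1(k^{-1}+E^{-3/4})W,\label{I1}\\
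\I\big[Q^+(W,W)+W\nu[W]\big]&\le CW.\label{I2}
\end{align}
\end{lemma}
\begin{proof}
Functions of $E$ commute with $\I$. The weights $W_2$ and $\widetilde W_1=(1+t)^sW_1$ are invariant under the flow and increasing in $t$. Therefore
\begin{equation}\label{super}
\I[\nu W_2+\partial_tW_2]\le W_2,\qquad\I\big[(\nu+|\theta'|H)\widetilde W_1\big]\le\widetilde W_1.
\end{equation}
Young's inequality gives $(1+t)^{-s}n^{\lambda'}\le n+(1+t)^{-10/9}$, so
\begin{equation}\label{young}
\zeta\le C\big(\nu+|\theta'|\sqrt E\big).
\end{equation}
By \eqref{dtW} and \eqref{super}, it follows that $\I[\zeta W_2]\le CW_2$.

If $E>\Lambda$, then $W_1\le W_2$ and $e^{-0.8E}W\le CE^{-1}\partial_tW_2$. In that case all three claims follow from Lemma \ref{collision}, \eqref{compare} and \eqref{super}. From now on let $E\le\Lambda$.

\underline{Step 1: Proof of \eqref{I0}.}
By \eqref{vir}, the damping factor is at most $Ce^{0.7sE}(1+t)^{-s}$. It remains to note that $(\lambda+\theta)H+0.7sE\le0.999E$.

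\underline{Step 2: Proof of \eqref{I1}.}
We have $W(t')\le(1+t-t')^sW(t)$ for $t'\le t$. So \eqref{vir} gives
\[
\I[e^{-0.8E}W]\le Ce^{-0.8E+0.7(1+s)E}W\le CE^{-1}W.
\]
In view of \eqref{Kbound} and \eqref{super}, it suffices to prove $\I[\nu W_1]\le CE^{1/4}W_1$. This is clear for $t\le2$. For $t\ge2$ put $t_*=t(2+E)^{-5}$. By \eqref{super}, the times $t'\ge t_*$ contribute at most $t_*^{-s}\widetilde W_1\le CE^{1/4}W_1$. For $t'\le t/2$, \eqref{rec} applied at the point $Z_{t'-t}z$ gives
\begin{equation}\label{early}
n(X_{t'-t})^a\exp\Big(-\int_{t'}^t\nu\Big)\le C(E^3/t)^a,\qquad a\in\{\lambda',1\}.
\end{equation}
Hence the times $t'\le t_*$ contribute at most $CE^{7/2}t^{-1}t_*^{1-s}\widetilde W_1\le CW_1$.

\underline{Step 3: Proof of \eqref{I2}.}
It remains to show $\I[\zeta W_1]\le CW_1$. By \eqref{super} and \eqref{young}, this holds for $t\le2$, and also for the part $t'\ge t/2$ of the integral. If $t\ge2$ and $t'\le t/2$, then $\widetilde W_1(t')\le e^{-cEt^{-\eta}}\widetilde W_1(t)$. By \eqref{early}, these times contribute at most
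\[
CE^{7/2}e^{-cEt^{-\eta}}\,t^{-\lambda'}t^{1-2s}\,\widetilde W_1\le Ct^{\frac72\eta+1-\lambda'-s}\,W_1.
\]
The last exponent is $0.0035+0.045-0.05<0$.
\end{proof}
We now fix $k=\max\{1,4C_1\}$, and with it $\delta_0$.

\section{A linear estimate uniform in the rotation}
Let $\mathscr X$ be the Banach space of Borel functions on $[0,T]\times\R^6$ with $\|f\|_{\mathscr X}=\sup|f|/W<\infty$. We say that $f$ has \emph{zero moments} if $\int(1,E,\ell)f(t)\,dz=0$ for almost every $t$. The goal of this section is the following.
\begin{proposition}\label{linear}
There is $C>0$ such that, for all $(\alpha,\beta,\omega)$ close enough to $(\alpha_0,1,0)$ with $\omega\ne0$, every $f\in\mathscr X$ with zero moments satisfies
\[
\|f\|_{\mathscr X}\le C\big\|f-\I[Kf]\big\|_{\mathscr X}.
\]
\end{proposition}

\subsection{Compactness and a Liouville theorem}
Let $\nu_M=\nu[M]$ and $K_Mg=Q^+(M,g)+Q^+(g,M)-M\nu[g]$. For functions on $(-\infty,0]\times\R^6$ set
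\[
\I_\infty[g](t,z)=\int_0^\infty\exp\Big(-\int_0^\tau\nu_M(Z_{-\tau'}z)\,d\tau'\Big)g(t-\tau,Z_{-\tau}z)\,d\tau.
\]
On each set $\{E\le R\}$, the frequency $\nu_M$ is bounded below by a positive constant.
\begin{lemma}\label{compact}
Suppose that $|g_j|\le C(1+|t|)E^{-10}$ and that $g_j\to0$ in distributions. Put $r_j=g_j-\I_\infty[K_Mg_j]$. If $r_j\to0$ in $L^1_{loc}$, then $g_j\to0$ in $L^1_{loc}$. If $r_j\to0$ uniformly on compact subsets of $(-\infty,0]\times\R^6$, then so does $g_j$.
\end{lemma}
\begin{proof}
Let $\psi_j(t,x)=\int\jb v|g_j|\,dv\le C(1+|t|)$. By \eqref{carleman} and the bound $\int|g(w)||v-w|^{-2}dw\le C\|g\|_{L^\infty}^{2/3}\|g\|_{L^1}^{1/3}$,
\begin{equation}\label{Kpsi}
|K_Mg_j|\le C(1+|t|)^{2/3}\psi_j^{1/3}.
\end{equation}
The functions $\tilde g_j=g_j-r_j$ are locally bounded and solve
\[
(\partial_t+v\cdot\nabla_x)\tilde g_j=\nabla_v\cdot(\tilde g_j\nabla\Phi)+K_Mg_j-\nu_M\tilde g_j.
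\]
The averaging lemma of \cite{DL3} states that velocity averages are compact in $L^2_{loc}$ when the functions are bounded in $L^2_{loc}$ and the right side is locally bounded in $L^2_{t,x}H^{-1}_v$. So $\int g_j\varphi(v)\,dv\to0$ in $L^2_{loc}$ for every test function $\varphi$. By (F2), $K_M$ restricted to bounded velocities is $e^{-\Phi(x)}$ times a fixed compact operator on $L^2_v$. Large velocities contribute uniformly little, by the argument for \eqref{Kpsi}. Hence $K_Mg_j\to0$ in $L^2_{loc}$. The flow preserves measure and energy, so $g_j\to0$ and $\psi_j\to0$ in $L^1_{loc}$.

Now let $r_j\to0$ locally uniformly. On each compact set, \eqref{Kpsi} gives
\begin{equation}\label{gpsi}
|g_j(t,z)|\le o(1)+C\int_0^\infty e^{-c\tau}\psi_j^{1/3}(t-\tau,X_{-\tau}(z))\,d\tau.
\end{equation}
It is therefore enough to show $\psi_j(t_j,x_j)\to0$ whenever $(t_j,x_j)\to(t,x)$. We integrate \eqref{gpsi} over bounded velocities and use the uniform tail bound. This reduces the claim to
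\[
\int_0^R\int_{B_R}\psi_j^{1/3}(t_j-\tau,X_{-\tau}(x_j,v))\,dvd\tau\to0\qquad\text{for each }R.
\]
The function $\det\partial_vX_{-\tau}(x,v)$ is real analytic in $(\tau,v)$ and nonzero for small $\tau>0$. So its zero set is null. Up to a set of arbitrarily small measure, $[0,R]\times B_R$ is thus covered by finitely many balls on which, for large $j$, the map $(\tau,v)\mapsto(t_j-\tau,X_{-\tau}(x_j,v))$ is injective with Jacobian bounded away from zero. On each ball we change variables and use $\psi_j\to0$ in $L^1_{loc}$.
\end{proof}

\begin{lemma}\label{liouville}
Suppose that $\D g+\nu_Mg=K_Mg$ in distributions on $\{t<0\}$, that $|g|\le Ce^{-0.9E}$, and that $g$ has zero moments. Then $g=0$.
\end{lemma}
\begin{proof}
We have $|\D g|\le Ce^{-0.8E}$. So $g$ is Lipschitz along almost every characteristic, and $g=\I_\infty[K_Mg]$ almost everywhere. With $\varphi=g/M$,
\[
\frac d{dt}\int\frac{g^2}M\,dz=-\frac12\int\B MM_*(\varphi'+\varphi'_*-\varphi-\varphi_*)^2\,d\sigma dv_*dz.
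\]
Since $\int g^2/M$ is bounded, the right side is integrable on $(-\infty,0)$.

Let $g_\infty$ be a weak-$*$ limit point of $g(\cdot-j)$ as $j\to\infty$. Its dissipation vanishes by lower semicontinuity. Thus $g_\infty(t,x,\cdot)/M\in\mathcal Q$ and $\D g_\infty=0$. By Lemma \ref{linrigid}, $g_\infty/M$ lies in the span of $1,E,\ell$. Its moments vanish, so $g_\infty=0$. By Lemma \ref{compact}, $g(\cdot-j)\to0$ in $L^1_{loc}$, and hence $\int_{-j-1}^{-j}\int g^2/M\to0$. Since $\int g^2/M$ is nonincreasing, $g=0$.
\end{proof}

\subsection{Proof of the linear estimate}
\begin{proof}[Proof of Proposition \ref{linear}]
Otherwise there are parameters tending to $(\alpha_0,1,0)$ and functions $f_j$ with zero moments such that $\|f_j\|_{\mathscr X}=1$ and $\|f_j-\I[Kf_j]\|_{\mathscr X}\to0$. Here $N,\Lambda,T,W,\nu$ and $K$ depend on $j$. Choose $(t_j,z_j)$ at which $|f_j|\ge W/2$. By \eqref{I1} and the choice of $k$, the energies $E(z_j)$ are bounded. Define
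\[
g_j(t,z)=(1+t_j)^sf_j(t_j+t,z)\quad\text{for }-t_j\le t\le0,\qquad g_j=0\quad\text{for }t<-t_j.
\]
Then $|g_j(0,z_j)|\ge c$. Since $(1+T)^sW_2\le C\Lambda^{10}e^{-\Lambda/5}E^{-10}$, for $t\ge-t_j$ we have
\begin{equation}\label{gj}
|g_j|\le(1+t_j)^sW(t_j+t)\le\Big(\frac{1+t_j}{1+t_j+t}\Big)^se^{-0.9E}+o(1)E^{-10}\le C(1+|t|)E^{-10}.
\end{equation}
The cores exhaust $\R^3$, and $|N-M|\le o(1)e^{-0.9E}$. So on each set $\{E\le R\}$ we have $\nu\to\nu_M$ uniformly and, by \eqref{carleman}, $|(K-K_M)g_j|\le o(1)(1+|t|)$. Hence $g_j-\I_\infty[K_Mg_j]\to0$ locally uniformly.

Pass to a subsequence along which $t_j$ is bounded or tends to infinity, and $g_j$ converges in distributions to some $g$. In both cases \eqref{gj} gives $|g|\le Ce^{-0.9E}$. The limit solves $\D g+\nu_Mg=K_Mg$. It has zero moments, because $E^{-10+3/2}\in L^1(\R^6)$. By Lemma \ref{liouville}, $g=0$. Lemma \ref{compact} then gives $g_j(0,z_j)\to0$, a contradiction.
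\end{proof}

\section{Metastability and escape of angular momentum}
\subsection{Proof of the metastability theorem}
\begin{proof}[Proof of Theorem \ref{main2}]
\underline{Step 1: Matching the moments.}
The map $(\alpha,\beta,\omega)\mapsto\int(1,E,\ell)N\,dz$ is $C^1$ near $(\alpha_0,1,0)$. This follows from dominated convergence, since the sets $\{|\omega\cdot\ell|=\delta_0E\}$ are null. Up to the sign of one column, its differential at that point is the Gram matrix of $1,E,\ell$ in $L^2(M\,dz)$. By the inverse function theorem, there are parameters within $C\eps$ of $(\alpha_0,1,0)$ for which $N$ has the moments of $F_0$.

Since $J(N)=0$ when $\omega=0$, and $\partial_\omega J(N)$ is close to a positive multiple of the identity, we have $|\omega|\sim|J|$. Thus $\Lambda\sim|J|^{-1/\kappa}$, and $T\ge T_J$ if $c$ is small. The function $f_0=F_0-N$ has vanishing moments and satisfies
\[
|f_0|\le\eps M+C\eps E^{3/2}e^{-(1-3\delta_0)E}\le C\eps e^{-0.999E}.
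\]
By \eqref{compare}, we also have $\|N^o\|_{\mathscr X}\le Ce^{-\Lambda/2}\le\eps$.

\underline{Step 2: The fixed point.}
Given $f\in\mathscr X$, let $\tilde f$ solve
\[
\tilde f=\I[K\tilde f]+\mathcal Sf_0+\I\big[Q(f+N^o,f+N^o)\big].
\]
The last two terms lie in $\mathscr X$ by Lemma \ref{duhamel}. By the last assertion of Lemma \ref{collision}, the Volterra series converges, so there is a unique solution in $\mathscr X$. Along characteristics,
\[
\D\tilde f=\one_{\mathcal C}\big(Q(N,\tilde f)+Q(\tilde f,N)\big)+Q(f+N^o,f+N^o).
\]
All terms decay exponentially in $E$, and the right side is orthogonal to $\mathcal Q$ at each $(t,x)$. Hence $\tilde f$ has zero moments. Proposition \ref{linear}, \eqref{I0} and \eqref{I2} give
\[
\|\tilde f\|_{\mathscr X}\le C\eps+C(\|f\|_{\mathscr X}+\eps)^2,\qquad
\|\tilde f_1-\tilde f_2\|_{\mathscr X}\le C(\|f_1\|_{\mathscr X}+\|f_2\|_{\mathscr X}+\eps)\|f_1-f_2\|_{\mathscr X}.
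\]
For small $\eps_0$, the map $f\mapsto\tilde f$ is a contraction of the ball of radius $2C\eps$. Its fixed point solves \eqref{pert}, and $|f|\le2C\eps W$.

\underline{Step 3: Admissibility and uniqueness.}
The solution $F=N+f$ decays exponentially in $E$. So it conserves mass, energy and angular momentum, and $F\ge0$ by Lemma \ref{unique}. Dropping the gain term gives $F\ge\frac12Me^{-C_T\sqrt E}$. Thus $|\log F|\le C_TE$, which justifies the entropy identity. Hence $F$ is admissible, and Lemma \ref{unique} gives uniqueness.

\underline{Step 4: Distance to the equilibria.}
For $t\le T$,
\[
\int W\,dz\le C(1+t)^{-s}+C\Lambda^5e^{-\Lambda/4}\le C(1+t)^{-s}.
\]
This proves \eqref{toN}. We have $\dist(N,\mathscr M)\le2\|N-e^{\alpha-\beta E}\|_{L^1}\le C|\omega|$. The function $\operatorname{sgn}(\omega\cdot\ell)$ is odd in $v$, so it is orthogonal to every element of $\mathscr M$. Therefore
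\[
\dist(N,\mathscr M)\ge\int\operatorname{sgn}(\omega\cdot\ell)N\,dz=\int e^{\alpha-\beta E}\sinh\big(\beta\min\{|\omega\cdot\ell|,\delta_0E\}\big)dz\ge c|\omega|.
\]
For $t\ge|J|^{-20}$, the right side of \eqref{toN} is at most $C\eps_0|J|$. This gives \eqref{plateau} when $\eps_0$ is small.
\end{proof}

\subsection{Escape and nonlinear instability}
\begin{proof}[Proof of Corollary \ref{escape}]
Let $S\subset\R^6$ be bounded and symmetric under $v\mapsto-v$. Then $\int_S\ell M_\beta\,dz=0$, so $\int_S\ell F(t)\,dz\to0$ by Theorem \ref{main1}.

(1) Take $S=B_R\times B_r$. By \eqref{apriori}, the region $B_R\times B_r^c$ contributes at most $CR/r$. Letting $t\to\infty$ and then $r\to\infty$ gives $\int_{|x|\le R}\ell F(t)\,dz\to0$, which is the first limit. Taking $S=\{E\le r\}$ gives
\[
|J|-o(1)\le\int_{E>r}|\ell|F(t)\,dz\le Cr^{1+\kappa-q}\int E^qF(t)\,dz.
\]
Since $r$ is arbitrary and $q>1+\kappa$, the second limit follows.

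(2) If the supremum were finite, $M^{-\lambda}F(t)$ would be bounded in $L^2$. By the Cauchy--Schwarz inequality, $\int E^2F(t)\,dz$ would be bounded, and so would
\[
\int E^2\big(Q^+(F,F)+F\nu[F]\big)dz\le C\int\Big(\int E^3F\,dv\Big)^2dx.
\]
We could then integrate the equation against $\ell$, so $F$ would conserve angular momentum. This contradicts (1) with $q=2$.
\end{proof}

\section{Appendix: two auxiliary lemmas}
The first lemma is a stable form of the classification in \cite{CDHMMS,HJL}.
\begin{lemma}\label{linrigid}
Let $U$ be the product of a compact interval and a closed ball centered at the origin. There are $C$ and $k_0$ with the following property. Let $q=\mathsf a+\mathsf b\cdot v+\mathsf cE$ have coefficients that are smooth on $U$. If the coefficients of the polynomial $v\mapsto\D q$ have $C^{k_0}(U)$ norm at most $\eta$, then $\sup_U|q-q_*|_{\mathcal Q}\le C\eta$ for some $q_*\in\operatorname{span}\{1,E,\ell_1,\ell_2,\ell_3\}$.

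If the coefficients are distributions on $(-\infty,0)\times\R^3$ and $\D q=0$, then $q$ belongs to this span.
\end{lemma}
\begin{proof}
We write $\equiv$ for equality up to $O(\eta)$, together with the finitely many derivatives that are needed. Comparing powers of $v$ in $\D q$ gives
\[
\nabla\mathsf c\equiv0,\qquad\nabla^{\rm sym}\mathsf b+\tfrac12\partial_t\mathsf c\,\mathrm{Id}\equiv0,\qquad
\nabla\mathsf a+\partial_t\mathsf b\equiv0,\qquad\partial_t\mathsf a+\Phi\,\partial_t\mathsf c-\nabla\Phi\cdot\mathsf b\equiv0.
\]
The first relation gives $\mathsf c\equiv\mathsf c_0(t)$. Second derivatives of $\mathsf b$ are combinations of first derivatives of $\nabla^{\rm sym}\mathsf b$. So the second relation gives
\[
\mathsf b\equiv\mathsf b_0(t)+\omega(t)\times x-\tfrac12\mathsf c_0'x.
\]
The curl of the third relation gives $\omega'\equiv0$, and then $\mathsf a\equiv\mathsf a_0(t)-\mathsf b_0'\cdot x+\frac14\mathsf c_0''|x|^2$. The fourth becomes
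\[
\mathsf a_0'-\mathsf b_0''\cdot x+\tfrac14\mathsf c_0'''|x|^2+\mathsf c_0'\big(\Phi+\tfrac12x\cdot\nabla\Phi\big)-\mathsf b_0\cdot\nabla\Phi\equiv0.
\]
The nine functions of $x$ that appear here are real analytic. The five groups have the distinct growth orders $0,1,2,p,p-1$. So the functions are linearly independent on any ball, and $\mathsf a_0'\equiv0$, $\mathsf c_0'\equiv0$, $\mathsf b_0\equiv0$. Since $(\omega\times x)\cdot v=\omega\cdot\ell$, the first claim follows. The same computation with equalities proves the second.
\end{proof}

The second lemma is a weak--strong uniqueness statement in the spirit of \cite{Lions}. Its use of the energy inequality follows \cite{Lu}.
\begin{lemma}\label{unique}
Let $G$ solve \eqref{BE} along characteristics on $[0,T]$, with $|G|\le Ce^{-aE}$ for some $a>0$. Suppose that $G(0)\ge0$ has mass one. Then $G\ge0$, and every admissible solution $F$ with datum $G(0)$ equals $G$.
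\end{lemma}
\begin{proof}
First let $w=G_-$. Along characteristics,
\[
\D w\le Q^+(|G|,w)+Q^+(w,|G|)+w\,\nu[|G|].
\]
Next, assuming $G\ge0$, let $w=(G-F)_+$. Since $F\ge G-w\ge0$,
\[
\D w\le Q^+(G,w)+Q^+(w,G)+G\,\nu[(F-G)_+].
\]
The function $G$ conserves energy. So the energy inequality for $F$ gives $\int E(F-G)_+\le\int Ew$.

In both cases $w\le|G|$. The pre-post collisional change of variables shows that $Y=\int Ew\,dz$ satisfies, for every $R\ge1$,
\[
Y(t)\le C\int_0^t\!\int E^{3/2}w\,dzdt'\le C\int_0^t\big(\sqrt R\,Y+e^{-aR/2}\big)dt'.
\]
Gronwall's lemma gives $Y\le CTe^{-aR/2+CT\sqrt R}$. Letting $R\to\infty$, we obtain $w=0$. The first case gives $G\ge0$. The second gives $F\ge G$, and equality of the masses gives $F=G$.
\end{proof}

\end{document}
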